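\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\df}{\operatorname{def}}
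\newcommand{\codim}{\operatorname{codim}}
\newcommand{\Log}{\mathbf{Log}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\sm}{\mathrm{sm}}

\begin{document}

\title[Principalization without stacks]{Principalization of ideals on toroidal varieties, without stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Abramovich, Temkin and W{\l}odarczyk principalize ideals on toroidal varieties of characteristic $0$, functorially for all logarithmically smooth morphisms, by extracting roots of monomials and passing to Deligne--Mumford stacks. We show that neither roots nor stacks are needed. The same functoriality is achieved by normalized blowings up of ideals generated by ordinary parameters and monomials.

As a consequence, logarithmic varieties have a projective desingularization by toroidal varieties which commutes with all logarithmically smooth morphisms, including Kummer covers and logarithmic blowings up. Both results extend to families, after a modification of the base.
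\end{abstract}

\maketitle
\setcounter{tocdepth}{1}

\section{Introduction}

\subsection{The problem}

\subsubsection{Logarithmic functoriality}
Hironaka's theorem \cite{Hironaka} turns an ideal on a smooth variety of characteristic $0$ into the ideal of a normal crossings divisor, and this can be done compatibly with smooth morphisms \cite{Wlodarczyk}. Abramovich, Temkin and W{\l}odarczyk asked for compatibility with all \emph{logarithmically} smooth morphisms. This class contains toric blowings up and covers branched along the boundary, and it is the class one meets in semistable reduction. Their main result \cite[Theorem 1.2.2]{ATW} is a principalization with this property.

It comes with three changes to the classical framework. The ambient space acquires toroidal singularities, the centers involve roots of monomials, and the output is a Deligne--Mumford stack even when the input is a variety. The first change is inherent in the question, since the source of a logarithmically smooth morphism to a smooth variety can be singular.

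\subsubsection{Roots and stacks}
The other two changes have been regarded as consequences of the stronger functoriality, see \cite[\S\S1.1.2, 2.5]{ATW} and \cite[\S1.1]{Temkin-notes}. The stack structure can be removed at the end, but the result is only known to commute with those logarithmically smooth morphisms which are \emph{quasi-saturated} \cite[Theorem 8.3.4]{ATW}. This excludes Kummer covers and the simplest logarithmic blowings up. As \cite[Remark 8.3.5(3)]{ATW} records, no way was known to obtain the full functoriality among varieties.

We show that the full functoriality can be had without roots and without stacks.

\subsection{The main results}
Throughout, $K$ is a field of characteristic $0$ with the trivial logarithmic structure. Logarithmic structures are fine and saturated, and so are all fiber products.

\subsubsection{Principalization}
A \emph{center} is an ideal which is \'etale locally of the form
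\[
(x_1,\dots,x_r,m_1,\dots,m_s),
\]
where the $x_i$ are ordinary parameters and the $m_j$ are monomials. By its \emph{blowing up} we mean the usual normalized blowing up, with the exceptional divisor added to the boundary. See Definition~\ref{def:center}.

\begin{theorem}[Principalization]\label{th:princ}
Let $X$ be a logarithmically smooth scheme or Deligne--Mumford stack over $K$, and let $\cI\subseteq\cO_X$ be an ideal.
\begin{enumerate}
\item {\bf Existence:} There is a canonical sequence $X_n\to\dots\to X_0=X$ of blowings up of centers lying over $V(\cI)$, such that every $X_i$ is logarithmically smooth and $\cI\cO_{X_n}$ is an invertible monomial ideal. In particular $X_n\to X$ is projective, and all the $X_i$ are schemes if $X$ is one.
\item {\bf Functoriality:} For every logarithmically smooth morphism $Y\to X$, the sequence of $\cI\cO_Y$ is obtained by pulling back the sequence of $\cI$ and omitting the blowings up of the unit ideal.
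\end{enumerate}
\end{theorem}

Our centers are the Kummer centers of \cite{ATW} in which no root is taken, so this strengthens \cite[Theorem 1.2.2]{ATW}. As in that paper, the blowing up of the zero ideal is empty. Thus components of $X$ on which $\cI$ vanishes are discarded.

\subsubsection{Desingularization}
We write $Z^\sm$ for the logarithmically smooth locus of $Z$.

\begin{theorem}[Desingularization]\label{th:res}
Let $Z$ be a logarithmic scheme or Deligne--Mumford stack of finite type over $K$.
\begin{enumerate}
\item {\bf Existence:} There is a canonical projective morphism $Z_\res\to Z$, with $Z_\res$ logarithmically smooth, which is an isomorphism over $Z^\sm$. The preimage of $Z\smallsetminus Z^\sm$ lies in the boundary of $Z_\res$. In particular $Z_\res\to Z$ is birational if $Z^\sm$ is dense.
\item {\bf Functoriality:} For every logarithmically smooth morphism $Y\to Z$ we have $Y_\res=Y\times_ZZ_\res$.
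\end{enumerate}
\end{theorem}

This has the functoriality of \cite[Theorem 1.2.4]{ATW} together with the representability of \cite[Theorem 8.3.4]{ATW}. Unlike those theorems, it does not require $Z$ to be locally equidimensional.

\subsubsection{Families}\label{sec:families}
A \emph{base} is a noetherian, quasi-excellent, logarithmically regular scheme over $\QQ$. A \emph{base modification} is a morphism of bases which is projective and birational on the underlying schemes. Let $Z\to B$ be a logarithmic scheme of finite type over a base. A \emph{submersion} $Y/C\to Z/B$ consists of an arbitrary morphism of bases $C\to B$ and a logarithmically smooth morphism $Y\to Z\times_BC$. Submersions thus include all base changes and all logarithmically smooth morphisms.

Our algorithm makes sense over any base. As in \cite{ATW-relative}, it may then meet an ideal which is not a center. In that case we say that it \emph{fails}.

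\begin{theorem}[Relative version]\label{th:rel}
Let $B$ be a base.
\begin{enumerate}
\item Let $X\to B$ be a logarithmically smooth morphism of schemes and $\cI\subseteq\cO_X$ an ideal. After a base modification the algorithm succeeds, and gives a sequence as in Theorem~\ref{th:princ}(1) whose terms are logarithmically smooth over the base. Whenever it succeeds for $\cI$, it succeeds for the pullback of $\cI$ by any submersion, and gives the pulled back sequence, less the blowings up of the unit ideal.
\item Let $Z$ be a logarithmic scheme of finite type over $B$. After a base modification, $Z$ has a canonical desingularization $Z_\res\to Z$ (Definition~\ref{def:canonical}). It has the properties in Theorem~\ref{th:res}(1), with logarithmic smoothness taken over the base. Whenever $Z_\res$ exists and $Y/C\to Z/B$ is a submersion, $Y_\res$ exists and equals $Y\times_ZZ_\res$.
\end{enumerate}
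\end{theorem}

\subsection{Conventions and prerequisites}\label{sec:conventions}

\subsubsection{Toroidal schemes}
Logarithmic structures are taken in the \'etale topology, logarithmically smooth morphisms are of finite type, and stacks have quasi-compact separated diagonal. A morphism is \emph{projective} if it is representable, proper, and has a relatively ample invertible sheaf.

A \emph{toroidal $B$-scheme} is a scheme $X$ which is logarithmically smooth over a base $B$. It is logarithmically regular. Hence it is normal, the \emph{interior} $U_X$ on which the logarithmic structure is trivial is dense, and the logarithmic structure consists of the functions which are invertible on $U_X$; see \cite[4.1, 8.2, 11.6]{Kato-toric} and \cite[\S2]{Niziol}. These functions are the \emph{monomials}, and $X\smallsetminus U_X$ is the \emph{boundary}. An ideal is \emph{monomial} if it is \'etale locally generated by a set of monomials, possibly empty.

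We write $\Omega_X$ for the locally free sheaf of logarithmic differentials of $X/B$, and $\cD_X$ for its dual. The sections of $\cD_X$ are the $B$-derivations $\xi$ with $\xi(m)\in(m)$ for all monomials $m$. They are closed under the Lie bracket and preserve monomial ideals.

\subsubsection{Results used}
By \cite[Theorems 1.1, 4.6]{Olsson} there is an algebraic stack $\Log_B$, locally of finite presentation over $B$, which classifies logarithmic structures over $B$. A morphism $X\to B$ is logarithmically smooth exactly when $X\to\Log_B$ is smooth, and $\Omega_X=\Omega_{X/\Log_B}$. In particular the \emph{Jacobian criterion} holds: a strict closed subscheme of a toroidal $B$-scheme $X$ is logarithmically smooth over $B$ at $p$ if and only if its ideal is generated near $p$ by functions whose differentials are linearly independent in $\Omega_X\otimes\kappa(p)$.

From the literature on resolution we quote one statement.

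\begin{theorem}[Abramovich--Temkin--W{\l}odarczyk]\label{th:monomial}
Let $\cN$ be an ideal on a toroidal $B$-scheme $X$ with $\cD_X(\cN)\subseteq\cN$.
\begin{enumerate}
\item If $B=\Spec K$, then $\cN$ is monomial \cite[Theorem 3.4.2]{ATW}.
\item In general there is a base modification $B'\to B$ such that $\cN\cO_{X\times_BB'}$ is monomial. This is the monomialization theorem of \cite[Section 3]{ATW-relative}; see also \cite{ATW-monomialization}.
\end{enumerate}
\end{theorem}

Part (2) is used only for Theorem~\ref{th:rel}. A reader interested in varieties may take $B=\Spec K$ everywhere.

\subsection{Comparison with earlier methods}

\subsubsection{Logarithmically functorial algorithms}
The method of \cite{ATW} was extended to families in \cite{ATW-relative}. The representable desingularization stated there commutes with base change, but on the source it is again limited to quasi-saturated morphisms. Quek \cite{Quek} combined logarithmic functoriality with the weighted blowings up of \cite{ATW-weighted,McQuillan}, and his algorithm produces Deligne--Mumford stacks. That of Abramovich and Quek \cite{AQ} produces Artin stacks. Weighted methods now reach excellent and quasi-excellent schemes \cite{Temkin-dream,Wlodarczyk-qe}, and \cite{Wlodarczyk-qe} also yields projective resolutions. A resolution by regular schemes, however, cannot commute with all logarithmically smooth morphisms.

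\subsubsection{The induction}
Hironaka's method reduces the order $d$ of an ideal by solving a problem about a marked ideal, the coefficient ideal, on a hypersurface of maximal contact. The roots in \cite{ATW} come from the marking: a monomial ideal with marking $a$ is removed by blowing up its $a$-th root.

We use neither markings nor coefficient ideals. Let $\cT$ be the ideal of derivatives of $\cI$ of order less than $d$, and let $\cH$ be the homogenization of $\cI$. We principalize $\cT$ and then $\cH$. Three observations make this an induction.
\begin{enumerate}
\item The ideal $\cT$ contains a parameter, so it is a problem in one variable fewer.
\item The ideal $\cH$ is preserved by the vector fields in $\cT\cdot\cD_X$. Once $\cT$ is principalized these have no common zero, so $\cH$ too becomes a problem in one variable fewer.
\item These vector fields generate $\cH$ from $\cI$ in $d-1$ steps. Once $\cH$ is principalized, the transform of $\cI$ therefore has order less than $d$.
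\end{enumerate}
The ``number of variables'' is the corank of the module of vector fields preserving the ideal. It is used only to prove termination and plays no part in the choice of centers. The centers are given by global formulas, so no local constructions have to be glued.

\subsubsection{Borrowed ideas}
The homogenization is due to W{\l}odarczyk \cite{Wlodarczyk}, who used it to compare hypersurfaces of maximal contact. Its invariance under $\cT\cdot\cD_X$ is Koll\'ar's MC-invariance \cite[3.53]{Kollar}. The logarithmic framework and the cleaning step come from \cite{ATW,ATW-relative}; cleaning goes back to \cite{Kollar-toroidal}, and related uses of logarithmic derivations appear in \cite{BB}. The operators $\Delta_k$ below are logarithmic versions of Boardman's Jacobian extensions \cite{Boardman}. The passage from principalization to desingularization follows \cite{EV} and \cite[Section 7]{ATW}. What is new here is the induction just described.

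\tableofcontents

\section{The principalization algorithm}\label{sec:outline}
In this section we describe the algorithm and prove Theorems~\ref{th:princ} and~\ref{th:rel}(1). We use several statements whose proofs are given in Sections~\ref{sec:basic} and~\ref{sec:order}. From here through Section~\ref{sec:order}, $X$ is a toroidal $B$-scheme unless we say otherwise.

\subsection{Centers and admissible sequences}
Functions $x_1,\dots,x_r$ on an open subset of $X$ are \emph{independent} if their differentials are linearly independent in every fiber of $\Omega_X$ over that subset. Over $K$, and at a common zero, this says that they are part of a system of ordinary parameters in the sense of \cite{ATW}.

\begin{definition}\label{def:center}
An ideal $\cJ$ is a \emph{center} if every point of $V(\cJ)$ has an \'etale neighborhood with a \emph{presentation}
\[
\cJ=(x_1,\dots,x_r,m_1,\dots,m_s),\qquad r,s\ge0,
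\]
in which the $x_i$ are independent and the $m_j$ are monomials. The \emph{blowing up} $\sigma\colon X'\to X$ of $\cJ$ is the normalization of $\Bl_\cJ X$. Its logarithmic structure consists of the functions invertible on $\sigma^{-1}(U_X\smallsetminus V(\cJ))$.
\end{definition}

A \emph{symmetry} of an ideal $\cI$ is a section $\xi$ of $\cD_X$ over an open set $V$ such that $\xi(\cI)\subseteq\cI$. If $\sigma\colon X'\to X$ is a composition of blowings up, we say that $\xi$ \emph{lifts} to $X'$ if the rational vector field it defines is a section of $\cD_{X'}$ over $\sigma^{-1}(V)$. We denote the lift by the same letter.

\begin{proposition}[See Section~\ref{sec:blowups}]\label{prop:blowup}
Let $\sigma\colon X'\to X$ be the blowing up of a center $\cJ$.
\begin{enumerate}
\item $X'$ is a toroidal $B$-scheme, and $\cJ\cO_{X'}$ is an invertible monomial ideal.
\item If $Y/C\to X/B$ is a submersion, then $\cJ\cO_Y$ is a center and its blowing up is $Y\times_XX'$.
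\item Let $x_1,\dots,x_k\in\cJ$ be independent, let $H=V(x_1,\dots,x_k)$, and let $e$ be a local generator of $\cJ\cO_{X'}$. The functions $x_i/e$ are independent near each of their common zeros. The subscheme $H'\subseteq X'$ they define is the blowing up of the center $\cJ|_H$.
\item Every symmetry of $\cJ$ lifts to $X'$.
\end{enumerate}
\end{proposition}

A center $\cJ$ is \emph{$\cI$-admissible} if $\cI\subseteq\cJ$. The \emph{transform} of $\cI$ is then the ideal $(\cJ\cO_{X'})^{-1}\cdot\cI\cO_{X'}$. A sequence of blowings up is \emph{$\cI$-admissible} if each center contains the current transform of $\cI$. The centers of such a sequence $X'\to X$ lie over $V(\cI)$. The last transform $\cI'$ satisfies
\[
\cI\cO_{X'}=\cE\cdot\cI',
\]
where $\cE$, the product of the pullbacks of the centers, is an invertible monomial ideal. If $\cI\subseteq\cK$, then every $\cK$-admissible sequence is $\cI$-admissible.

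\begin{definition}
A \emph{principalization} of $\cI$ is an $\cI$-admissible sequence $X'\to X$ with $\cI'=\cO_{X'}$. It is \emph{equivariant} if every symmetry of $\cI$ lifts to $X'$.
\end{definition}

\subsection{Example: avoiding a square root}\label{sec:example}
Let $X=\Spec K[x,u]$ with boundary $u=0$, and let $\cI=(x^2,u)$. This is the ideal for which \cite[\S2.5]{ATW} introduces the Kummer center $(x,u^{1/2})$.

Our algorithm first blows up $\cT=(x,u)$, the ideal generated by $\cI$ and its logarithmic derivatives. The transform of $\cI$ is trivial on the $u$-chart. On the $x$-chart it is $(x,u/x)$. This is a monomial ideal, and blowing it up ends the process. For the ideal $(x^2-u)$ the first two centers are the same. They principalize its homogenization $(x^2,u)$ and leave the transform $(1-u/x^2)$, which has order $1$.

On the cover $u=v^2$ the ideal $\cI$ becomes $(x^2,v^2)$. Since $v\partial_v(v^2)=2v^2$, the first center is $(x,v^2)$, which is the pullback of $\cT$. It is not the more obvious center $(x,v)$. We return to this in Section~\ref{sec:limits}.

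\subsection{Rank, order and defect}

\begin{definition}
Let $\cI$ be an ideal and $k\ge0$. The \emph{Jacobian extension} $\Delta_k(\cI)$ is the ideal generated by $\cI$ and the determinants
\[
\det(\xi_i f_j)_{0\le i,j\le k},\qquad \xi_i\in\cD_X,\quad f_j\in\cI.
\]
Its iterates $\cI=\Delta_k^0(\cI)\subseteq\Delta_k^1(\cI)\subseteq\cdots$ stabilize at an ideal $\Delta_k^\infty(\cI)$. The \emph{$k$-order} of $\cI$ is
\[
\ord_k(\cI)=\inf\{d\mid\Delta_k^d(\cI)=\cO_X\}\in\NN\cup\{\infty\}.
\]
We say that $\cI$ has \emph{rank $\ge k$} if, near every point of $V(\cI)$, it contains $k$ independent functions.
\end{definition}

Thus $\cI$ has rank $\ge k+1$ if and only if $\Delta_k(\cI)=\cO_X$. Having rank $\ge k$ passes to larger ideals and to pullbacks by submersions. By Proposition~\ref{prop:blowup}(3) it also passes to transforms.

\begin{lemma}[See Section~\ref{sec:jacobian}]\label{lem:delta}
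Let $\cI$ be an ideal on $X$.
\begin{enumerate}
\item If $Y/C\to X/B$ is a submersion, then $\Delta_k(\cI\cO_Y)=\Delta_k(\cI)\cO_Y$.
\item Every symmetry of $\cI$ is a symmetry of $\Delta_k(\cI)$.
\item Let $x_1,\dots,x_c\in\cI$ be independent, let $H$ be their zero scheme, and let $\cD^x\subseteq\cD_X$ be the submodule annihilating them. Then
\[
\Delta_{c+k}(\cI)|_H=\Delta_k(\cI|_H)\qquad\text{and}\qquad\Delta_c(\cI)=\cI+\cD^x(\cI).
\]
\end{enumerate}
\end{lemma}

So for an ideal of rank $\ge k$ the operator $\Delta_k$ differentiates along a toroidal subscheme $H\supseteq V(\cI)$ of codimension $k$, although its definition does not mention $H$.

\begin{definition}
Let $\cI$ have rank $\ge k$. For $p\in X$, let $S_p(\cI)\subseteq\cD_X\otimes\kappa(p)$ be the subspace of values of symmetries of $\cI$ defined near $p$. The \emph{$k$-defect} of $\cI$ is
\[
\df_k(\cI)=\max_{p\in V(\cI)}\bigl(\codim S_p(\cI)-k\bigr),
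\]
with the convention $\df_k(\cO_X)=-1$.
\end{definition}

If $p\in V(\cI)$, then $S_p(\cI)$ annihilates the differentials of all elements of $\cI$. Hence $\df_k(\cI)\ge0$ whenever $\cI\ne\cO_X$.

\begin{lemma}[See Section~\ref{sec:symmetries}]\label{lem:defect}
Let $\cI$ have rank $\ge k$.
\begin{enumerate}
\item A base change increases neither $\ord_k(\cI)$ nor $\df_k(\cI)$.
\item Let $X'\to X$ be an $\cI$-admissible sequence, with transform $\cI'$. A symmetry of $\cI$ which lifts to $X'$ is a symmetry of $\cI'$. If all symmetries of $\cI$ lift, then $\df_k(\cI')\le\df_k(\cI)$.
\end{enumerate}
\end{lemma}

\subsection{Cleaning}
The first step makes the order finite.

\begin{proposition}[See Section~\ref{sec:cleaning}]\label{prop:clean}
Let $\cI$ have rank $\ge k$, and put $\cJ=\Delta_k^\infty(\cI)$.
\begin{enumerate}
\item If $B=\Spec K$, then $\cJ$ is a center. In general it becomes one after a base modification.
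\item Suppose that $\cJ$ is a center. Then all symmetries of $\cI$ lift to its blowing up, and the transform of $\cI$ has finite $k$-order.
\end{enumerate}
\end{proposition}

\subsection{Lowering the order}
Let $\cI$ have rank $\ge k$, and suppose that $d=\ord_k(\cI)$ is finite and positive. Put
\begin{equation}\label{eq:TH}
\cT=\Delta_k^{d-1}(\cI),\qquad \cH=\sum_{i=0}^{d-1}\cT^i\cdot\Delta_k^i(\cI).
\end{equation}
Then $\cT$ has rank $\ge k+1$, and
\begin{equation}\label{eq:inclusions}
\cI+\cT^d\ \subseteq\ \cH\ \subseteq\ \cT .
\end{equation}
The next statement is the heart of the paper.

\begin{proposition}[See Section~\ref{sec:homogenization}]\label{prop:round}
In this situation:
\begin{enumerate}
\item $\df_{k+1}(\cT)<\df_k(\cI)$.
\item Let $X_1\to X$ be an equivariant principalization of $\cT$, and let $\cH_1$ be the transform of $\cH$. Then $\df_k(\cH_1)<\df_k(\cI)$.
\item Let, moreover, $X_2\to X_1$ be an equivariant principalization of $\cH_1$. Then $X_2\to X$ is $\cI$-admissible, all symmetries of $\cI$ lift to $X_2$, and the transform $\cI_2$ of $\cI$ satisfies $\ord_k(\cI_2)<d$.
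\end{enumerate}
\end{proposition}

\subsection{The recursion}\label{sec:algorithm}
For an ideal $\cI$ of rank $\ge k$ we define a procedure $\cP_k(\cI)$. If $\cI=\cO_X$ it does nothing. Otherwise it runs the following steps, in which $X$ and $\cI$ always denote the current scheme and the current transform.

\smallskip\noindent{\sc Step 1:} \emph{Cleaning.} Blow up $\Delta_k^\infty(\cI)$, unless it is the unit ideal. If it is not a center, the procedure fails.

\smallskip\noindent{\sc Step 2:} \emph{Rounds.} While $d=\ord_k(\cI)\ge2$, perform the following \emph{round}. Form $\cT$ and $\cH$ as in \eqref{eq:TH}. Run $\cP_{k+1}(\cT)$, and then run $\cP_k(\cH_1)$ on the resulting transform $\cH_1$ of $\cH$.

\smallskip\noindent{\sc Step 3:} \emph{Raising the rank.} Now $\ord_k(\cI)\le1$, so $\cI$ has rank $\ge k+1$. Run $\cP_{k+1}(\cI)$.

\smallskip
The procedure \emph{succeeds} if it stops after finitely many calls, none of which fails. Its output is the sequence of all the blowings up performed. The algorithm of the main theorems is $\cP_0$.

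The call $\cP_0(\cI)$ ends with a call of $\cP_1$ in Step 3, which ends with a call of $\cP_2$, and so on. We refer to Step 1 of the call of $\cP_k$ in this chain as the \emph{$k$-th main cleaning} of $\cI$. It is applied to a transform of $\cI$ itself, and not to an auxiliary ideal.

\begin{lemma}\label{lem:correct}
If $\cP_k(\cI)$ succeeds, its output is an equivariant principalization of $\cI$. In any run, after Step 1 and after each completed round, the current ideal has rank $\ge k$, finite $k$-order, and $k$-defect at most that of the input. Each completed round lowers the $k$-order.
\end{lemma}

\begin{proof}
Suppose the first assertion is known for the calls completed so far in Step 2. Propositions~\ref{prop:clean}(2) and~\ref{prop:round}(3), with Lemma~\ref{lem:defect}(2), give the remaining assertions. They also show that the sequence performed so far is admissible for the input, and that the symmetries of the input lift to symmetries of the current ideal. Following it by an equivariant principalization in Step 3 gives an equivariant principalization of the input. So the first assertion holds by induction on the depth of the recursion.
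\end{proof}

\begin{proposition}[Functoriality]\label{prop:functorial}
Let $Y/C\to X/B$ be a submersion. If $\cP_k(\cI)$ succeeds, then so does $\cP_k(\cI\cO_Y)$, and each of its three steps is the pullback of the corresponding step for $\cI$, with blowings up of the unit ideal omitted. The same holds for Step 1 and the completed rounds of an unfinished run.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:blowup}(2), an admissible sequence on $X$ pulls back to an admissible sequence on $Y$, compatibly with transforms. The morphisms between corresponding terms are again submersions. If an ideal pulls back to the unit ideal, then so do all the centers of any sequence admissible for it. This settles the case $\cI\cO_Y=\cO_Y$.

In general we use induction on the depth of the recursion. Step 1 commutes with pullback by Lemma~\ref{lem:delta}(1). Consider a round on $X$ with order $d$. By the same lemma, the current ideal on $Y$ has $k$-order at most $d$. If its order is $d$, then its ideals \eqref{eq:TH} are $\cT\cO_Y$ and $\cH\cO_Y$, and the induction hypothesis applies to the two calls of the round. If its order is less than $d$, then $\cT\cO_Y=\cO_Y$. By \eqref{eq:inclusions} also $\cH\cO_Y=\cO_Y$, so the round pulls back to a trivial sequence.

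When Step 2 ends on $X$, the order on $Y$ is at most $1$, so Step 2 has ended on $Y$ too. The induction hypothesis then applies to Step 3.
\end{proof}

\begin{proposition}[Termination]\label{prop:termination}
Let $\cI$ have rank $\ge k$. If $B=\Spec K$, then $\cP_k(\cI)$ succeeds. In general it succeeds after a base modification.
\end{proposition}

\begin{proof}
We use induction on $\delta=\df_k(\cI)$, for all $B$, $X$ and $k$ at once. If $\delta=-1$ there is nothing to do, so let $\delta\ge0$.

First let $B=\Spec K$. Step 1 can be performed by Proposition~\ref{prop:clean}(1). At the start of a round the current ideal has defect at most $\delta$, by Lemma~\ref{lem:correct}. The call $\cP_{k+1}(\cT)$ succeeds by Proposition~\ref{prop:round}(1) and induction. Its output is equivariant, so the call $\cP_k(\cH_1)$ succeeds by Proposition~\ref{prop:round}(2) and induction. The order is finite and each round lowers it, so Step 2 ends. In Step 3 the current ideal is either trivial or has $\df_{k+1}=\df_k-1<\delta$. So this call succeeds as well.

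Over a general base we argue in the same way, and modify the base before Step 1 and before each call, as Proposition~\ref{prop:clean}(1) and the induction hypothesis allow. The steps already completed are replaced by their pullbacks, by Proposition~\ref{prop:functorial}. Neither the defect nor the order increases, by Lemma~\ref{lem:defect}(1). If a modification made during a round lowers the order of the ideal with which the round began, we abandon that round and proceed with the lower order. Otherwise $\cT$ and $\cH$ are replaced by their pullbacks and the round is completed. Either way the order drops, so finitely many modifications suffice.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{th:princ} and~\ref{th:rel}(1)]
Every ideal has rank $\ge0$. For schemes, take the output of $\cP_0(\cI)$ and apply Lemma~\ref{lem:correct} and Propositions~\ref{prop:functorial} and~\ref{prop:termination}.

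If $X$ is a Deligne--Mumford stack, choose a strict \'etale surjection $V\to X$ from a scheme of finite type. The two projections $V\times_XV\to V$ are surjective, so no center becomes trivial under pullback. By functoriality, the two pullbacks of $\cP_0(\cI\cO_V)$ agree term by term. Hence the centers descend, one after another, and define a sequence of blowings up of $X$. Independence of $V$ and functoriality can be checked on \'etale covers, where they follow from the case of schemes.
\end{proof}

For desingularization we need one more property, the analogue of \cite[Proposition 2.9.3]{ATW}.

\begin{proposition}[Closed embeddings]\label{prop:reembed}
Let $H\subseteq X$ be a strict closed subscheme, locally defined by $c$ independent functions, and let $\cI$ contain its ideal $\cI_H$. If $\cP_0(\cI|_H)$ succeeds, then so does $\cP_0(\cI)$. The terms of the first sequence are strict closed subschemes of the terms of the second, and corresponding centers have the same zero scheme. The $k$-th main cleaning of $\cI|_H$ corresponds to the $(k+c)$-th main cleaning of $\cI$, and the main cleanings of $\cI$ of index less than $c$ are trivial.
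\end{proposition}

\begin{proof}
For $k<c$ we have $\Delta_k(\cI)=\cO_X$, so $\cP_0(\cI)$ passes directly to $\cP_c(\cI)$.

Restriction is a bijection from ideals containing $\cI_H$ to ideals on $H$. By Lemma~\ref{lem:delta}(3) it carries $\Delta_{k+c}$ to $\Delta_k$. So it matches ranks and orders, with the index shifted by $c$, and it matches the ideals \eqref{eq:TH}. It matches centers with centers by Lemma~\ref{lem:exchange} below. By Proposition~\ref{prop:blowup}(3), the situation persists after an admissible blowing up, and transforms commute with restriction. Induction on the depth of the recursion now identifies $\cP_{k+c}$ on $X$ with $\cP_k$ on $H$, step by step.
\end{proof}

\section{Parameters, blowings up and derivations}\label{sec:basic}

\subsection{Independent functions}
Let $x_1,\dots,x_k$ be independent and let $H$ be their zero scheme. By the Jacobian criterion $H$ is a toroidal $B$-scheme, and $\Omega_H=\Omega_X|_H/(dx_1,\dots,dx_k)$. Locally there are $\partial_1,\dots,\partial_k\in\cD_X$ dual to the $dx_i$, and then
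\begin{equation}\label{eq:split}
\cD_X=\cD^x\oplus\bigoplus_{i=1}^k\cO_X\partial_i,\qquad \cD^x|_H=\cD_H .
\end{equation}
For a submersion $g\colon Y/C\to X/B$, the map $g^*\Omega_X\to\Omega_Y$ is locally a split injection. So independent functions pull back to independent functions.

\begin{lemma}\label{lem:exchange}
An ideal $\cJ$ containing $x_1,\dots,x_k$ is a center if and only if $\cJ|_H$ is one. In that case, near a point of $V(\cJ)$, any presentation $(z_1,\dots,z_r,m_1,\dots,m_s)$ of $\cJ$ has $r\ge k$, and it remains a presentation when $k$ suitably chosen $z_l$ are replaced by $x_1,\dots,x_k$.
\end{lemma}

\begin{proof}
Given a presentation near $p\in V(\cJ)$, write $x_i=\sum a_{il}z_l+\sum b_{ij}m_j$. The $z_l$ and $m_j$ vanish at $p$, and so does $dm_j=m_j\,d\log m_j$. Hence $dx_i=\sum a_{il}(p)\,dz_l$ at $p$, and $(a_{il})$ has an invertible minor of size $k$. This permits the exchange. Restricting the new presentation to $H$ shows that $\cJ|_H$ is a center.

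Conversely, parameters and monomials on $H$ lift \'etale locally to $X$. A lift of a presentation of $\cJ|_H$, together with the $x_i$, is a presentation of $\cJ$.
\end{proof}

\subsection{Blowing up a center}\label{sec:blowups}
Most of Proposition~\ref{prop:blowup} is known from \cite{ATW,ATW-relative}. We include a proof, which is short in the absence of roots.

\begin{proof}[Proof of Proposition~\ref{prop:blowup}]
All the assertions are \'etale local on $X$ and are trivial off $V(\cJ)$. So assume that $\cJ=(x_1,\dots,x_r,m_1,\dots,m_s)$ is a presentation on $X$. Then $X'$ is covered by the normalizations of the usual charts, one for each generator.

\emph{The chart of a monomial $m=m_1$.} Let $X_m$ be the open subscheme of the logarithmic blowing up of $(m_1,\dots,m_s)$ on which $m$ generates this ideal. It is logarithmically \'etale over $X$ and is an isomorphism over $X\smallsetminus V(m)$. It is finite over $X\times\bA^{s-1}$ by means of the functions $m_j/m$. Consider the strict closed subscheme
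\[
W=V(x_1-my_1,\dots,x_r-my_r)\subseteq X_m\times\bA^r,
\]
where $\bA^r$ has coordinates $y_i$ and the trivial logarithmic structure. The differentials of its equations are
\begin{equation}\label{eq:relations}
dx_i-m\,(dy_i+y_i\,d\log m).
\end{equation}
Where $m\ne0$ they are linearly independent because of the terms $dy_i$. Where $m=0$ they equal the $dx_i$, and are again linearly independent. Hence $W$ is a toroidal $B$-scheme.

In particular $W$ is normal. Since $m$ is a monomial on $W$, the open set $W\smallsetminus V(m)=X\smallsetminus V(m)$ is dense in $W$ and contains $U_W$. Also $W$ is finite over the closure of this open set in $X\times\bA^{r+s-1}$, and that closure is the $m$-chart of $\Bl_\cJ X$. So $W$ is the $m$-chart of $X'$, with the logarithmic structure of Definition~\ref{def:center}. By \eqref{eq:relations}, the $dy_i$ are linearly independent at every point of $W$ where $m=0$.

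\emph{The chart of a parameter $x_1$.} Give $\bA^1$ the logarithmic structure of its coordinate $t$, and put $X^+=V(x_1-t)\subseteq X\times\bA^1$. Its underlying scheme is $X$. The equation has differential $dx_1-t\,d\log t$. Hence $X^+$ is a toroidal $B$-scheme with interior $U_X\smallsetminus V(x_1)$, on which $x_2,\dots,x_r$ are independent and $x_1$ is a monomial. The previous construction, applied to $X^+$ and the monomial $x_1$, gives the $x_1$-chart of $X'$.

This proves (1). A submersion pulls a presentation back to a presentation, and the constructions of $X_m$, $W$ and $X^+$ commute with pullback. The resulting identifications of charts are the identity on a dense open set, so they glue. This proves (2).

For (3), Lemma~\ref{lem:exchange} allows us to assume that the given functions are the first $k$ parameters of the presentation. The assertion does not depend on the generator $e$. The scheme $H'$ misses the charts of $x_1,\dots,x_k$. On the other charts it is given by $y_1=\dots=y_k=0$. We saw that these functions are independent along the exceptional divisor, and off this divisor the claim is clear. Setting them equal to zero in the equations of $W$ gives the corresponding chart for $\cJ|_H$.

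For (4), work on the chart of a generator $e$. There $\Omega_{X'}$ is generated by $\sigma^*\Omega_X$, by $d\log e$, and by the $d(x_i/e)$. If $\xi(\cJ)\subseteq\cJ$, then $\xi(e)/e$ and
\[
\xi(x_i/e)=\frac{\xi(x_i)}{e}-\frac{x_i}{e}\cdot\frac{\xi(e)}{e}
\]
are regular on this chart. So $\xi$ takes regular values on generators of $\Omega_{X'}$, and therefore lifts.
\end{proof}

\subsection{Jacobian extensions}\label{sec:jacobian}

\begin{proof}[Proof of Lemma~\ref{lem:delta}]
The map $d\colon\cI\to\Omega_X/\cI\Omega_X$ is $\cO_X$-linear, and $\Delta_k(\cI)/\cI$ is its ideal of minors of size $k+1$. So $\Delta_k(\cI)$ can be computed from any generators of $\cI$ and any local basis of $\cD_X$.

(1) Generators of $\cI$ pull back to generators of $\cI\cO_Y$, and composing with the locally split injection $g^*\Omega_X\to\Omega_Y$ does not change ideals of minors.

(2) Let $\xi$ be a symmetry of $\cI$. We have $\xi(\xi_if_j)=\xi_i(\xi f_j)+[\xi,\xi_i]f_j$. So $\xi(\det(\xi_if_j))$ is a sum of determinants of the same kind, in each of which either one $f_j$ is replaced by $\xi f_j\in\cI$, or one $\xi_i$ is replaced by $[\xi,\xi_i]\in\cD_X$.

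(3) Use generators $x_1,\dots,x_c,f_1,\dots,f_l$ of $\cI$, and a basis of $\cD_X$ made of $\partial_1,\dots,\partial_c$ and a basis $(\theta_i)$ of $\cD^x$. Elementary operations turn the Jacobian matrix into a block diagonal matrix, whose blocks are the identity of size $c$ and $(\theta_if_j)$. Its minors of size $c+k+1$ generate the same ideal as the minors of size $k+1$ of $(\theta_if_j)$. Both formulas follow, using \eqref{eq:split}.
\end{proof}

\subsection{Symmetries}\label{sec:symmetries}
Let $\sigma\colon X'\to X$ be a sequence of blowings up, and let $p=\sigma(p')$. The natural map $\cD_{X'}\to\sigma^*\cD_X$ sends the lift of $\xi$ to $\sigma^*\xi$, as one sees on a dense open set. Hence the induced map
\begin{equation}\label{eq:tangent}
\cD_{X'}\otimes\kappa(p')\longrightarrow\bigl(\cD_X\otimes\kappa(p)\bigr)\otimes_{\kappa(p)}\kappa(p')
\end{equation}
sends the value of the lift at $p'$ to the value of $\xi$ at $p$. In particular, if vector fields are linearly independent at $p$ and lift to $X'$, their lifts are linearly independent at $p'$.

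\begin{proof}[Proof of Lemma~\ref{lem:defect}]
(1) The claim on the order follows from Lemma~\ref{lem:delta}(1). For a base change $g\colon Y=X\times_BC\to X$ we have $\cD_Y=g^*\cD_X$, and symmetries of $\cI$ pull back to symmetries of $\cI\cO_Y$. This gives the claim on the defect.

(2) A lifted symmetry preserves $\cI\cO_{X'}=\cE\cI'$. It also preserves the invertible monomial ideal $\cE$, and hence it preserves $\cI'$. The sheaves $\cD_{X'}$ and $\sigma^*\cD_X$ have the same rank, and $\sigma$ maps $V(\cI')$ into $V(\cI)$. The inequality now follows from the remark on \eqref{eq:tangent}.
\end{proof}

\section{Order and defect of the transforms}\label{sec:order}

\subsection{A bound for the order}
For a submodule $\cG\subseteq\cD_X$, let $\cG^{(\le b)}(\cI)$ be the ideal generated by the elements $\xi_1\cdots\xi_jf$ with $0\le j\le b$, $\xi_i\in\cG$ and $f\in\cI$. By the Leibniz rule, $\cG$ maps $\cG^{(\le b)}(\cI)$ into $\cG^{(\le b+1)}(\cI)$.

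\begin{lemma}\label{lem:key}
Let $\cI\subseteq\cK$ be ideals, let $\sigma\colon X'\to X$ be a principalization of $\cK$, and let $b\ge0$. Suppose that near each point of $V(\cI)$ there are independent functions $x_1,\dots,x_k\in\cI$ and a submodule $\cG\subseteq\cD^x$ such that
\begin{enumerate}
\item[(a)] the sections of $\cG$ lift to $X'$, and
\item[(b)] $\cK\subseteq\cG^{(\le b)}(\cI)$.
\end{enumerate}
Then the transform $\cI'$ of $\cI$ satisfies $\ord_k(\cI')\le b$.
\end{lemma}

\begin{proof}
It suffices to show that $\Delta_k^b(\cI')$ is the unit ideal near each point $p'\in V(\cI')$. Choose $x_i$ and $\cG$ near $\sigma(p')$, and let $e$ generate $\cK\cO_{X'}$ near $p'$. Then $e$ is a monomial and $\cI\cO_{X'}=e\cI'$. The functions $x'_i=x_i/e$ lie in $\cI'$. They are independent near $p'$, by Proposition~\ref{prop:blowup}(3) applied to each blowing up in turn.

Let $\xi\in\cG$. By (a) the function $\xi(e)/e$ is regular. Since $\xi(x_i)=0$, we get
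\[
\xi(x'_i)=-x'_i\,\xi(e)/e\in(x'_i).
\]
Decompose $\xi$ by \eqref{eq:split} on $X'$ as $\xi=\theta+\sum\xi(x'_i)\partial'_i$, with $\theta\in\cD^{x'}$. Let $\cA$ be any ideal containing the $x'_i$. The second summand of $\xi$ takes all its values in $\cA$, and $\theta(\cA)\subseteq\Delta_k(\cA)$ by Lemma~\ref{lem:delta}(3). Hence $\xi(\cA)\subseteq\Delta_k(\cA)$, and so
\[
\xi(e\cA)\subseteq e\,\Delta_k(\cA).
\]
By induction on $j$, it follows that $\xi_1\cdots\xi_jf\in e\,\Delta_k^j(\cI')$ for all $\xi_i\in\cG$ and $f\in\cI$. Now (b) gives $(e)=\cK\cO_{X'}\subseteq e\,\Delta_k^b(\cI')$, and we cancel $e$.
\end{proof}

\subsection{The cleaning center}\label{sec:cleaning}

\begin{proof}[Proof of Proposition~\ref{prop:clean}]
Choose $b$ with $\cJ=\Delta_k^b(\cI)$. Cover $V(\cI)$ by finitely many open subsets of $X$, on each of which $\cI$ contains independent functions $x_1,\dots,x_k$. On such a subset Lemma~\ref{lem:delta}(3) gives
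\[
\cD^x(\cJ)\subseteq\cJ\qquad\text{and}\qquad\cJ=(\cD^x)^{(\le b)}(\cI).
\]

(1) The first relation shows that $\cJ|_H$ is stable under $\cD_H$, where $H=V(x_1,\dots,x_k)$. Apply Theorem~\ref{th:monomial} to the disjoint union of these schemes $H$. It shows that all the ideals $\cJ|_H$ are monomial, after a base modification if $B\neq\Spec K$. By Lemma~\ref{lem:exchange}, $\cJ$ is then a center.

(2) Symmetries of $\cI$ preserve $\cJ$ by Lemma~\ref{lem:delta}(2), so they lift by Proposition~\ref{prop:blowup}(4). Sections of $\cD^x$ also preserve $\cJ$, and so lift. The blowing up of $\cJ$ is a principalization of $\cJ$, so Lemma~\ref{lem:key} applies with $\cK=\cJ$ and $\cG=\cD^x$.
\end{proof}

\subsection{The homogenized ideal}\label{sec:homogenization}
Let $\cI$, $d$, $\cT$ and $\cH$ be as in \eqref{eq:TH}, and abbreviate $\Delta^i=\Delta_k^i(\cI)$.

\begin{lemma}\label{lem:H}
On an open set where $\cI$ contains independent functions $x_1,\dots,x_k$, put $\cG=\cT\cdot\cD^x$. Then
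\begin{enumerate}
\item the sections of $\cG$ are symmetries of $\cT$ and of $\cH$;
\item $\cH\subseteq\cG^{(\le d-1)}(\cI)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:delta}(3), $\Delta^{i+1}=\Delta^i+\cD^x(\Delta^i)$.

(1) Sections of $\cG$ take their values in $\cT$, so they preserve $\cT$ and its powers. Therefore
\[
\cG(\cT^i\Delta^i)\subseteq\cT^i\Delta^i+\cT^{i+1}\Delta^{i+1}.
\]
For $i<d-1$ both terms are summands of $\cH$. For $i=d-1$ the last term is $\cT^d$, which lies in $\cH$ by \eqref{eq:inclusions}.

(2) We show by induction that $\cT^i\Delta^i\subseteq\cG^{(\le i)}(\cI)$. This is clear for $i=0$. Modulo $\cT^i\Delta^i$, the ideal $\cT^{i+1}\Delta^{i+1}$ is generated by the elements $ts\,\theta(f)$ with $t\in\cT$, $s\in\cT^i$, $\theta\in\cD^x$ and $f\in\Delta^i$. With $\xi=t\theta\in\cG$ we have
\[
ts\,\theta(f)=\xi(sf)-\xi(s)f .
\]
Both $sf$ and $\xi(s)f$ lie in $\cT^i\Delta^i\subseteq\cG^{(\le i)}(\cI)$. So the right hand side lies in $\cG^{(\le i+1)}(\cI)$.
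\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:round}]
By Lemma~\ref{lem:delta}(2), a symmetry of $\cI$ preserves every $\Delta^i$, and hence preserves $\cT$ and $\cH$. By Lemma~\ref{lem:H}(1), so do the sections of $\cG$.

(1) We have $V(\cT)\subseteq V(\cI)$ and $S_p(\cT)\supseteq S_p(\cI)$. Hence $\df_{k+1}(\cT)\le\df_k(\cI)-1$.

(2) The sequence $X_1\to X$ is $\cH$-admissible by \eqref{eq:inclusions}, and $\cH_1$ has rank $\ge k$. A common symmetry of $\cT$ and $\cH$ lifts to $X_1$ by equivariance, and is a symmetry of $\cH_1$ by Lemma~\ref{lem:defect}(2).

If $\cH_1$ is the unit ideal there is nothing to prove, because $\df_k(\cI)\ge0$. Otherwise let $p_1\in V(\cH_1)$, with image $p\in V(\cH)$. By \eqref{eq:inclusions}, $p\in V(\cT)\subseteq V(\cI)$. It suffices to show that
\[
\dim S_{p_1}(\cH_1)>\dim S_p(\cI).
\]
Choose symmetries $\xi_1,\dots,\xi_l$ of $\cI$ whose values form a basis of $S_p(\cI)$. They lift to symmetries of $\cH_1$. We construct one more.

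Choose independent $x_1,\dots,x_k\in\cI$ near $p$. We have $\cT+\cD^x(\cT)=\Delta_k(\cT)=\cO_X$, and $\cT$ vanishes at $p$. So there are $z\in\cT_p$ and $\theta\in\cD^x_p$ with $\theta(z)=1$. The ideal $\cT\cO_{X_1}$ is invertible, so it is generated at $p_1$ by some $t\in\cT_p$. Put
\[
\eta=t\theta\in\cG .
\]
It lifts to a symmetry of $\cH_1$.

The value of $\eta$ in $\cD_{X_1}\otimes\kappa(p_1)$ is not zero. Indeed, $z$ lies in the monomial ideal $(t)=\cT\cO_{X_1,p_1}$, so every element of $\cD_{X_1,p_1}$ maps $z$ into $(t)$. If $\eta$ belonged to $\mathfrak m_{p_1}\cD_{X_1,p_1}$, we would get $t=\eta(z)\in\mathfrak m_{p_1}t$. This is impossible, since $t$ is not a zero divisor.

On the other hand $t(p)=0$. So the map \eqref{eq:tangent} kills the value of $\eta$, while it sends the values of $\xi_1,\dots,\xi_l$ to linearly independent vectors. Hence $\xi_1,\dots,\xi_l,\eta$ are linearly independent at $p_1$, as required.

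(3) The composition $X_2\to X$ is a principalization of $\cH\supseteq\cI$, and so it is $\cI$-admissible. A common symmetry of $\cT$ and $\cH$ lifts to a symmetry of $\cH_1$, and therefore lifts to $X_2$. This applies to the symmetries of $\cI$ and to the sections of $\cG$. By Lemma~\ref{lem:H}(2) we may apply Lemma~\ref{lem:key} with $\cK=\cH$ and $b=d-1$. It gives $\ord_k(\cI_2)\le d-1$.
\end{proof}

\section{From principalization to desingularization}\label{sec:nonembedded}

\subsection{The embedded case}

\subsubsection{Horizontal parts}
Let $\cJ$ be a center on a toroidal $B$-scheme $X$, with a local presentation $(x_1,\dots,x_r,m_1,\dots,m_s)$. If $s>0$, then $V(\cJ)$ lies in the boundary. If $s=0$, then $V(\cJ)$ is a toroidal $B$-scheme in which $V(\cJ)\cap U_X$ is dense. So the points of the second kind form an open and closed subscheme of $V(\cJ)$, independent of the presentations. We call it the \emph{horizontal part} of the center. Its formation commutes with submersions.

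\subsubsection{The construction}
Let $Z=V(\cI)\subseteq X$ be a strict closed subscheme, and suppose that $\cP_0(\cI)$ succeeds. Let $W_k$ be the horizontal part of the center of the $k$-th main cleaning, and put
\[
W(X,\cI)=\coprod_kW_k .
\]
This is a toroidal $B$-scheme. Since the centers contain the pullback of $\cI$, it has a projective morphism to $Z$.

\begin{lemma}\label{lem:W}
In this situation:
\begin{enumerate}
\item For a submersion $Y/C\to X/B$ we have $W(Y,\cI\cO_Y)=Y\times_XW(X,\cI)$.
\item $W(X,\cI)$ does not change if $Z$ is embedded in $X\times\bA^c$ through the zero section.
\item The morphism $W(X,\cI)\to Z$ is an isomorphism over $Z^\sm$, and it maps the interior of $W(X,\cI)$ into $Z^\sm$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (1) and (2) follow from Propositions~\ref{prop:functorial} and~\ref{prop:reembed}.

Near a point of $Z^\sm$ we have $\cI=(x_1,\dots,x_c)$ with independent $x_i$. By (1) we may assume this holds on $X$. Then $\Delta_k(\cI)=\cO_X$ for $k<c$, and $\Delta_c(\cI)=\cI$. So the algorithm performs a single blowing up, the $c$-th main cleaning, with center $\cI$. Thus $W(X,\cI)=Z$.

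For the last assertion, let the $k$-th main cleaning take place on $X_i$, with center $\cJ=\Delta_k^\infty(\cI_i)$, where $\cI_i$ is the transform of $\cI$. Near a point $q\in W_k$ the ideal $\cJ$ is generated by $r$ independent functions. Since $\Delta_k(\cJ)=\cJ$ vanishes at $q$, we have $r\le k$. But $\cI_i\subseteq\cJ$ contains $k$ independent functions, and by Lemma~\ref{lem:exchange} these generate $\cJ$. So $\cI_i=\cJ$ near $q$.

If $q$ is in the interior, it lies on no exceptional divisor. Near $q$, the map $X_i\to X$ is then a strict open immersion which identifies $\cI_i$ with $\cI$, and hence $W_k$ with $Z$. So $q$ maps into $Z^\sm$.
\end{proof}

\subsection{Local embeddings}
By an \emph{embedding} we mean a strict closed immersion into a toroidal $B$-scheme. The following is a relative form of the results of \cite[\S7.1]{ATW}. We use the fact that an \'etale scheme over a closed subscheme extends, locally on the source, to an \'etale scheme over the ambient scheme \cite[18.1.1]{EGA}.

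\begin{lemma}\label{lem:embed}
Let $Z$ be a logarithmic scheme of finite type over $B$.
\begin{enumerate}
\item \'Etale locally, $Z$ has an embedding.
\item Let $Z\subseteq X_1$ and $Z\subseteq X_2$ be embeddings, and suppose that $\Omega_{X_1}$ and $\Omega_{X_2}$ have the same rank at $p\in Z$. Then there are an \'etale neighborhood $Z'$ of $p$, an embedding $Z'\subseteq X_3$, and strict \'etale $B$-morphisms $X_3\to X_j$ extending $Z'\to Z$, such that $Z'=Z\times_{X_j}X_3$ for $j=1,2$.
\item Let $Z\subseteq X$ be an embedding and $Y\to Z$ logarithmically smooth. \'Etale locally on $Y$, we have $Y=Z\times_XX'$ for a logarithmically smooth $X'\to X$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take a smooth atlas $V$ of the open substack of $\Log_B$ which classifies saturated structures. \'Etale locally the morphism $Z\to\Log_B$ lifts to $V$. After shrinking, $Z$ and $V$ are affine, and $Z$ is closed in some $V\times\bA^n$.

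(2) Let $N$ be the common rank. The algebraic space $P=X_1\times_{\Log_B}X_2$ receives a morphism from $Z$. It is strict and smooth over each $X_j$, of relative dimension $N$ at the image of $p$. The morphism $Z\to P$ is unramified. So, after passing to \'etale neighborhoods $Z'$ and $P'$, it becomes a closed immersion of schemes, with ideal $\cA$.

Since $Z'\to X_j$ is unramified, the differentials of elements of $\cA$ span $\Omega_{P'/X_j}$ at the chosen point. Take $N$ general $\QQ$-linear combinations of generators of $\cA$. Their differentials form a basis for both values of $j$. Hence, after shrinking, their zero scheme $X_3\supseteq Z'$ is \'etale over $X_1$ and $X_2$. The map $Z'\to Z\times_{X_j}X_3$ is a closed immersion of \'etale $Z$-schemes, so its image is open and closed. Remove the complement of the image from $X_3$, for $j=1,2$.

(3) Choose locally a chart $X\to A_M=\Spec\QQ[M]$. By \cite[Theorem 3.5]{Kato-log}, $Y$ is \'etale locally strict and \'etale over $Z\times_{A_M}A_{M'}$, for a logarithmically smooth $A_{M'}\to A_M$. Extend it locally to a strict \'etale scheme $X'$ over $X\times_{A_M}A_{M'}$.
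\end{proof}

\subsection{Gluing}

\begin{definition}\label{def:canonical}
Let $Z$ be a logarithmic scheme or Deligne--Mumford stack of finite type over $B$. A \emph{canonical desingularization} of $Z$ is a projective morphism $Z_\res\to Z$ which, \'etale locally on $Z$, is isomorphic to $W(X,\cI)\to V(\cI)$ for an embedding on which $\cP_0(\cI)$ succeeds.
\end{definition}

\begin{proof}[Proof of Theorems~\ref{th:res} and~\ref{th:rel}(2)]
By Lemma~\ref{lem:W}(3), a canonical desingularization has the properties listed in Theorem~\ref{th:res}(1). It remains to prove uniqueness, functoriality and existence.

{\bf Uniqueness.} Suppose first that $Z$ is a scheme. A canonical desingularization is normal and separated over $Z$, it contains $Z^\sm$ as a dense open set, and its logarithmic structure is a sheaf of functions. So two of them admit at most one $Z$-isomorphism. Consequently, for any $Z$, it suffices to find an isomorphism \'etale locally.

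Given two local embeddings, extend a common \'etale neighborhood in $Z$ to the two ambient schemes. By Lemma~\ref{lem:W}(2) we may assume that their sheaves of differentials have the same rank. Lemmas~\ref{lem:embed}(2) and~\ref{lem:W}(1) then give the isomorphism.

{\bf Functoriality.} Let $Y/C\to Z/B$ be a submersion, and suppose that $Z_\res$ exists. The morphism $Y\times_ZZ_\res\to Y$ is projective. By Lemma~\ref{lem:embed}(3), applied over $C$, the submersion is locally induced by a submersion of ambient toroidal schemes. So $Y\times_ZZ_\res$ is a canonical desingularization of $Y$, by Lemma~\ref{lem:W}(1). This argument is \'etale local, and applies to stacks as well.

{\bf Existence.} By Lemma~\ref{lem:embed}(1) there are a strict \'etale surjection $Z^0\to Z$ and an embedding $Z^0=V(\cI)\subseteq X$. Multiplying the connected components of $X$ by affine spaces, we make the rank of $\Omega_X$ constant. By Proposition~\ref{prop:termination}, $\cP_0(\cI)$ succeeds, after a base modification if $B\ne\Spec K$. We must descend $W=W(X,\cI)$ from $Z^0$ to $Z$.

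Put $Z^1=Z^0\times_ZZ^0$. Extend the two projections $Z^1\to Z^0$ locally to \'etale schemes over $X$, and apply Lemma~\ref{lem:embed}(2). We obtain an \'etale cover $Z^2\to Z^1$, an embedding $Z^2\subseteq R$, and strict \'etale maps $q_1,q_2\colon R\to X$ extending the projections, with $q_1^{-1}(Z^0)=Z^2=q_2^{-1}(Z^0)$. We make $q_1$ and $q_2$ surjective by adding to $R$ a copy of $X$, corresponding to the diagonal of $Z^1$.

By Proposition~\ref{prop:functorial}, the two pullbacks of $\cP_0(\cI)$ to $R$ agree term by term. So the two pullbacks of each $W_k$ to $Z^2$ are isomorphic, compatibly with the exceptional ideals of the blowings up preceding the $k$-th main cleaning. By the uniqueness of isomorphisms, these isomorphisms descend to $Z^1$ and satisfy the cocycle condition.

The exceptional ideals restrict to invertible ideals on $W_k$, because $W_k$ is horizontal. A suitable product of their powers is ample over $Z^0$, and it is an ideal preserved by the descent datum. Descent is effective for schemes with a relatively ample invertible sheaf. Hence $W$ descends to a projective morphism $Z_\res\to Z$.
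\end{proof}

\section{The limits of the method}\label{sec:limits}

\subsection{Integral closure}
Ideals with the same integral closure are equivalent for the purposes of order reduction \cite[Lemma 5.1.7]{ATW}. Our algorithm distinguishes them. Its first center is $(x,v^2)$ for the ideal $(x^2,v^2)$ of Section~\ref{sec:example}, and $(x,v)$ for the integral closure $(x,v)^2$. This cannot be avoided: a logarithmically functorial method which sees only the integral closure does need stacks.

\begin{proposition}
Consider a rule which assigns to each nowhere zero ideal $\cI$ on a toroidal surface $X$ over $K$ a proper birational morphism of toroidal varieties $X'\to X$. Suppose that it makes $\cI$ invertible, is an isomorphism of logarithmic schemes off $V(\cI)$, and commutes with logarithmically \'etale morphisms. Then it assigns different morphisms to the ideals $(x^2,v^2)$ and $(x,v)^2$ on $Y=\Spec K[x,v]$ with boundary $v=0$.
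\end{proposition}

\begin{proof}
Suppose that both ideals are assigned $Y'\to Y$. Then $Y'$ dominates the blowing up of the origin. Let $V=\Spec K[v,y]$, with $y=x/v$, be the $v$-chart of that blowing up. The points of $V$ over which the map from $Y'$ is not an isomorphism of schemes form a finite set. The automorphisms $x\mapsto x+cv$, $c\in\QQ$, preserve $(x,v)^2$, and therefore lift to $Y'$. They act on $V$ by $y\mapsto y+c$, so this finite set is empty. Thus $V$ is open in $Y'$.

Let $X'\to X$ be the morphism assigned to $(x^2,u)$ on $X=\Spec K[x,u]$, with boundary $u=0$. By functoriality for $u=v^2$, the scheme $Y'$ is the normalization of $X'$ in $K(x,v)$. So $X'=Y'/\mu_2$, and $X'$ contains the open set
\[
V/\mu_2=\Spec K[v^2,vy,y^2].
\]
On this singular surface the boundary is contained in the image of $v=0$, which is a smooth curve. But a singular point of a toroidal surface lies on two branches of the boundary. This is a contradiction.
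\end{proof}

\subsection{Marked ideals}
The order reduction theorem \cite[Theorem 2.6.2]{ATW} for markings greater than $1$ has no analogue without roots, as \cite[\S2.5]{ATW} shows. Indeed, a nontrivial center $\cJ$ containing $(x^2,u)$ lies in $(x,u)$, so $u$ is not integral over $\cJ^2$. The roots are thus forced by order reduction of marked ideals, although not by principalization.

\subsection{What is not proved}
The base modification in Theorem~\ref{th:rel} is not claimed to be canonical. We also make no claim about logarithmically regular morphisms which are not submersions, or about quasi-excellent schemes lacking derivations. The ideals \eqref{eq:TH} depend on the module of derivations used, so those cases would need a further idea.

\end{document}
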